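\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\title[Multi-affine differential inequalities on Stein manifolds]{The h-principle for first order multi-affine differential inequalities on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the h-principle, with Runge approximation, for holomorphic maps from a Stein manifold to $\C^m$ subject to any first order differential inequality that is affine in each component separately. The forbidden jets may form a hypersurface, and no invariance or nondegeneracy is assumed. In particular, there are only topological obstructions to finding a holomorphic function that is noncritical on all leaves of a nonsingular holomorphic foliation, which answers a question of Forstneri\v c. The proof peels compact sets by non-characteristic cuts, and crosses each cut with a doubly exponential oscillation that absorbs the periods.
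\end{abstract}

\section{Introduction}\label{sec:intro}
Immersions are usually constructed and classified by solving the problem for the derivative alone and then invoking an h-principle. The model is the theorem of Smale and Hirsch \cite{smale,hirsch}. It underlies the work of Ekholm--Takase \cite{e-t} and Kinjo \cite{kinjo}, who have classified immersions $S^3\looparrowright\R^4$ arising from immersed disk bundles and from immersed plumbings along Dynkin diagrams. Up to orientation, Kinjo's plumbings are the Milnor fibers of simple singularities, and N\'emethi--Pint\'er \cite{n-p} and Tanabe \cite{tanabe} have related her immersions to holomorphic maps. This leads one to ask how much of the h-principle itself survives in the holomorphic category.

Gunning and Narasimhan \cite{g-n} have shown that every open Riemann surface immerses holomorphically in $\C$. For a Stein manifold of dimension $n$, Eliashberg and Gromov \cite{e-g}, \cite[\S2.1.5]{pdr} have proved the h-principle for holomorphic immersions into $\C^m$ with $m>n$. Forstneri\v c \cite{acta} has proved it for submersions to $\C^m$ with $m<n$; see \cite{icm} for a recent survey. In the last two theorems the forbidden jets have complex codimension at least two, and both proofs depend on this. For codimension one, Forstneri\v c has pointed out a possible obstruction of Picard type and posed three problems \cite[\S1]{acta}. The third asks whether a submersion $(f_1,\dots,f_q)$ can be completed by one more function, keeping $f_1,\dots,f_q$ fixed, whenever this is formally possible. In this paper we prove a general holomorphic h-principle that allows codimension one and contains all these statements.

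Let $X$ be a Stein manifold, let $J=\C\oplus T^*X$ be the bundle of $1$-jets of holomorphic functions, and write $ju=(u,du)$. A holomorphic function on the total space of $J^{\oplus m}$ is \textit{multi-affine} if, on each fiber, it is affine in each of the $m$ summands when the others are fixed. A \textit{multi-affine relation} is a set
\[
\cR=\bigl\{F\in J^{\oplus m}\bigm| (D_1(F),\dots,D_l(F))\neq0\bigr\},
\]
where $D_1,\dots,D_l$ are multi-affine. A \textit{formal solution} is a continuous section of $\cR\to X$. A \textit{solution} is a holomorphic map $u\colon X\to\C^m$ such that $ju=(ju_1,\dots,ju_m)$ is a formal solution.

\begin{thm}\label{thm:main}
Let $\cR$ be a multi-affine relation over a Stein manifold $X$.
\begin{enumerate}[(a)]
\item Let $K\subset X$ be a compact $\cO(X)$-convex set, possibly empty. Let $F$ be a formal solution which near $K$ is the jet of a holomorphic map $f$. Then for every $\epsilon>0$ there is a solution $u\colon X\to\C^m$ such that $|u-f|<\epsilon$ on $K$ and $ju$ is homotopic to $F$ through formal solutions.
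\item Two solutions whose jets are homotopic through formal solutions are joined by a path of solutions.
\end{enumerate}
Thus $u\mapsto ju$ induces a bijection between the path components of the spaces of solutions and of formal solutions.
\end{thm}

The coefficients of the $D_i$ are arbitrary holomorphic functions, and they may vanish. Here are some consequences.

\begin{cor}\label{cor:rank}
Let $X$ be a Stein manifold.
\begin{enumerate}[(a)]
\item Let $E\subset TX$ be a holomorphic subbundle, integrable or not. Every continuous complex bundle map $E\to X\times\C^m$ of rank at least $r$ everywhere is homotopic, through such maps, to $du|_E$ for a holomorphic map $u\colon X\to\C^m$.
\item Let $f_1,\dots,f_q\in\cO(X)$, and let $\theta$ be a continuous $(1,0)$-form such that $df_1\wedge\dots\wedge df_q\wedge\theta$ has no zeros. Then $\theta$ is homotopic, through such forms, to $dg$ for some $g\in\cO(X)$.
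\item For $p\ge1$, every system of pointwise independent continuous $(p,0)$-forms is homotopic, through such systems, to a system of exact holomorphic forms.
\end{enumerate}
\end{cor}

Part (b) answers \cite[Problem~3]{acta}. Part (a) with $E=TX$ is the holomorphic form of Feit's theorem \cite{feit}. Together with the approximation in Theorem~\ref{thm:main}, it includes the theorems on immersions and submersions quoted above, and also the equidimensional case asked for in \cite[Problems~1 and~2]{acta}. For the immersions we started from we obtain the following.

\begin{cor}\label{cor:milnor}
Let $\pi\colon\C^{n+1}\to\C$ be holomorphic, $n\geq 1$, and let $B\subset\C$ be an open set of regular values. There is a holomorphic map $u\colon\pi^{-1}(B)\to\C^n$ that immerses every fiber of $\pi$. If $\pi$ defines a simple surface singularity and $B=\C\setminus\{0\}$, then the restriction of $u$ to a Milnor fiber is regularly homotopic, up to a reflection of $\R^4$, to the plumbed immersion of \cite{kinjo}.
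\end{cor}

Section~\ref{sec:tools} collects the approximation and gluing results that we use. Section~\ref{sec:cuts} deduces the corollaries and introduces cuts along a vector field. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Approximation and gluing on Stein manifolds}\label{sec:tools}
Throughout, $X$ is a Stein manifold, and a compact set is called \textit{convex} if it is $\cO(X)$-convex. A strongly pseudoconvex domain is relatively compact and smoothly bounded, but need not be connected. We put
\[
\ee(s)=\frac{e^s-1}{s},\qquad \ee(0)=1 .
\]

\subsection{Approximation}
\begin{thm}[Cartan, Oka--Weil; see {\cite[Chapter~2]{book}}]\label{thm:cartan}
Let $K\subset X$ be a convex compact set, $U$ a Stein open neighborhood of $K$, and $Y\subset X$ a closed subvariety.
\begin{enumerate}[(a)]
\item $K$ has neighborhood bases consisting of convex compact sets, of Stein domains that are Runge in $X$, and of strongly pseudoconvex domains.
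\item The restriction $\cO(U)\to\cO(Y\cap U)$ is surjective, hence open.
\item If $g\in\cO(U)$ and $g_0\in\cO(Y)$ agree on $Y\cap U$, then $g$ is a uniform limit on $K$ of functions $u\in\cO(X)$ with $u|_Y=g_0$.
\end{enumerate}
\end{thm}

We also need the classical quantitative form of the Oka--Weil theorem.

\begin{lem}\label{lem:bw}
Let $h$ be holomorphic near a convex compact set $K$, and let $Q\subset X$ be compact. There is a constant $C$ such that for every $\Lambda\ge1$ some $h_\Lambda\in\cO(X)$ satisfies $|h_\Lambda-h|\le e^{-\Lambda}$ on $K$ and $|h_\Lambda|\le e^{C\Lambda}$ on $Q$.
\end{lem}
\begin{proof}
Choose a closed embedding $\iota\colon X\to\C^\nu$ such that the preimage of the open unit polydisk contains $K$ and lies in the domain of $h$. By Theorem~\ref{thm:cartan}\,(b), $h=\hat h\circ\iota$ with $\hat h$ holomorphic on the polydisk. The Taylor polynomials of $\hat h$ converge geometrically on $\iota(K)$, and they grow at most exponentially with the degree on $\iota(Q)$.
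\end{proof}

A \textit{dominating spray} for a holomorphic submersion $Z\to X$ is a holomorphic vector bundle $\mathcal E\to Z$ with a holomorphic map $s\colon\mathcal E\to Z$ over $X$, such that $s(0_z)=z$ and $ds$ maps $\mathcal E_z$ onto the vertical tangent space at each $z$.

\begin{thm}[Gromov \cite{gromov89}, Forstneri\v c--Prezelj \cite{f-p}]\label{thm:oka}
Suppose that a holomorphic submersion $Z\to X$ has a dominating spray. Then every continuous section that is holomorphic near a convex compact set $K$ is homotopic to a holomorphic section, which can be taken arbitrarily close to it on $K$.
\end{thm}

\subsection{Gluing}
On a strongly pseudoconvex domain $W\Subset X$ there is a linear operator $T$ that solves $\bar\pa(T\alpha)=\alpha$ for bounded smooth $\bar\pa$-closed $(0,1)$-forms $\alpha$, with $\sup|T\alpha|\le C_W\sup|\alpha|$ (see \cite{kerzman,h-l}). Norms of forms refer to a fixed Hermitian metric on $X$.

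\begin{lem}\label{lem:glue}
Let $W=A\cup B$ with $A$ and $B$ open. Let $\chi\colon W\to[0,1]$ be a smooth function equal to $0$ near $W\setminus B$ and to $1$ near $W\setminus A$, and suppose that $\kappa=1+C_W\sup|\bar\pa\chi|$ is finite.
\begin{enumerate}[(a)]
\item There are linear operators $\mathcal A$ and $\mathcal B$ of norm at most $\kappa$, from $H^\infty(A\cap B)$ to $H^\infty(A)$ and $H^\infty(B)$, such that $\mathcal Af-\mathcal Bf=f$.
\item Let $\gamma(x,\theta)$ be holomorphic on $(A\cap B)\times\{|\theta|<r\}$, and suppose that $\eta=\sup|\gamma|$ satisfies $\kappa\eta\le r/4$. Then there are $\theta_A\in\cO(A)$ and $\theta_B\in\cO(B)$, bounded by $\kappa\eta$, such that
\[
\theta_A(x)=\theta_B(x)+\gamma(x,\theta_B(x)),\qquad x\in A\cap B .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $\mathcal Af=\chi f-T(f\bar\pa\chi)$ and $\mathcal Bf=(\chi-1)f-T(f\bar\pa\chi)$. This proves (a). By Cauchy's estimate, $|\pa_\theta\gamma|\le4\eta/3r$ for $|\theta|\le r/4$. So $f\mapsto\gamma(\cdot,\mathcal Bf)$ maps the ball $\|f\|\le\eta$ to itself, with Lipschitz constant at most $1/3$. For its fixed point $f$, take $\theta_A=\mathcal Af$ and $\theta_B=\mathcal Bf$.
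\end{proof}

\begin{rem}
We will apply Lemma~\ref{lem:glue} to changes of variable in the source, since these keep a derivative nonzero however small it is. This way of gluing is due to Forstneri\v c \cite[Theorem~4.1]{acta}. Here we need the explicit constant $\kappa$, because our overlaps will become thin.
\end{rem}

\section{Multi-affine relations and cuts}\label{sec:cuts}
\subsection{Examples}
The following examples deduce the two corollaries from Theorem~\ref{thm:main}. Recall that a holomorphic vector bundle on $X$ is generated by finitely many holomorphic sections. Hence the nonvanishing of a multi-affine map with values in such a bundle is a multi-affine relation.

\begin{ex}\label{ex:rank}
Let $V_1,\dots,V_s$ generate $E$. The $r\times r$ minors of the matrix $(V_iu_j)$ are multi-affine, and every bundle map $E\to X\times\C^m$ extends continuously to $TX$. This gives Corollary~\ref{cor:rank}\,(a). Part (b) is the case of the linear operator $g\mapsto df_1\wedge\dots\wedge df_q\wedge dg$.

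For (c), embed $X$ in $\C^\nu$ and write the $i$th form as $\alpha_i=\sum_{|I|=p-1}du_{iI}\wedge dx_I$. The exterior product of the $\alpha_i$, taken in the exterior algebra of the bundle $\Lambda^pT^*X$, is multi-affine in the jets of the $u_{iI}$. Every continuous $(p,0)$-form can be written as $\sum_I\theta_I\wedge dx_I$ with continuous $\theta_I$, so the given system comes from a formal solution.
\end{ex}

\begin{ex}\label{ex:milnor}
In Corollary~\ref{cor:milnor}, $X=\pi^{-1}(B)$ is Stein and $E=\ker d\pi$ is stably trivial of rank $n$. Since $X$ has the homotopy type of a complex of dimension at most $n+1\le2n$, the bundle $E$ is trivial. Corollary~\ref{cor:rank}\,(a) with $r=m=n$ gives $u$.

The Milnor fiber of a simple surface singularity is diffeomorphic to the plumbing along its Dynkin diagram (see \cite[\S2]{tanabe}). It has the homotopy type of a wedge of $2$-spheres, and $\pi_2(SO_4)=0$. By Hirsch's theorem for open manifolds, it has just two regular homotopy classes of immersions into $\R^4$, and a reflection exchanges them. This proves Corollary~\ref{cor:milnor}.
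\end{ex}

\subsection{Admissible pairs}\label{sub:adm}
Suppose now that there is one unknown function and one inequality. Then $D=L+b$ with $L$ linear on $J$, and we write
\[
Du=D(ju)=Vu+cu+b,
\]
where $V$ is a holomorphic vector field and $b,c\in\cO(X)$. We fix a \textit{holomorphic} section $F=(F^0,F^1)$ of $J$ such that $\Omega=D(F)$ has no zeros, and put
\[
Y=\{V=0\},\qquad Y'=\{V=0,\ c=0\}.
\]
On $Y'$ we have $Du=b=\Omega$ for every $u$.

\begin{defn}
A pair $(g,h)$ is \textit{admissible} on a compact set $S$ if $g$ is holomorphic near $S$, $h$ is continuous on $S$, and
\[
Dg=\Omega e^h\ \text{ on }S,\qquad h=0\ \text{ on }S\cap Y'.
\]
\end{defn}

\begin{rem}\label{rem:open}
\begin{enumerate}[(a)]
\item The function $h$ extends to a holomorphic logarithm of $Dg/\Omega$ near $S$. On $Y'$ it takes values in $2\pi i\mathbb Z$, so the pair is admissible on a neighborhood of $S$.
\item If $u$ is close to $g$ on a neighborhood of $S$, then $(u,h+\log(Du/Dg))$ is admissible on $S$. In particular, when $S$ is convex, an admissible pair can be approximated by admissible pairs with first entry in $\cO(X)$.
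\end{enumerate}
\end{rem}

\subsection{Cuts}
\begin{defn}\label{def:cut}
Let $\varphi$ be holomorphic on an open set containing a compact set $S$. A \textit{flow box} for $\varphi$ is an open subset $P$ of its domain with holomorphic coordinates $(\zeta,z)$ such that
\begin{enumerate}[(i)]
\item $P$ is the product of an open square $\{|\Re\zeta|,|\Im\zeta|<a\}$ and a polydisk;
\item $\varphi=e^\zeta$ and $V=N\pa_\zeta$ on $P$, where $N$ has no zeros.
\end{enumerate}
If the \textit{cap} $S\cap\{|\varphi|\ge1\}$ lies in a flow box, we say that $S^-=S\cap\{|\varphi|\le1\}$ is obtained from $S$ by a \textit{cut}.
\end{defn}

If $S$ is convex, then so is $S^-$, by the Oka--Weil theorem. The boundary of a strongly pseudoconvex domain is in general tangent to $V$ somewhere, so the usual exhaustion by smooth domains does not proceed by cuts. The next lemma shows that one can avoid all tangencies by allowing corners.

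\begin{lem}\label{lem:peel}
Let $K^*\subset Q$ be convex compact sets with $Y\cap Q\subset K^*$, and let $U$ be a neighborhood of $K^*$. Then there is a chain $Q=S_0\supset S_1\supset\dots\supset S_s$ in which each set is obtained from the previous one by a cut, and $K^*\subset S_s\subset U$.
\end{lem}
\begin{proof}
Let $\mathcal S$ be the family of sets obtained from $Q$ by finitely many cuts, made with functions $\varphi$ that are holomorphic near $Q$ and satisfy $|\varphi|<1$ on $K^*$. A cut of a set is also a cut of each compact subset, so $\mathcal S$ is closed under finite intersections. By compactness it suffices to show that the intersection $S_\infty$ of all its members is $K^*$. Suppose that it is larger.

Embed $X$ in $\C^\nu$. Since $K^*$ is convex, there are $f\in\cO(X)$ and $\delta>0$ such that the maximum of
\[
\rho(x)=\log|f(x)|+\delta|x|^2
\]
on $S_\infty$ is greater than all its values on $K^*$. Let $\Phi_t$ be the flow of $V$, defined near $Q$ for small $t\in\C$. Put
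\[
\rho_t=\rho\circ\Phi_t,\qquad m(t)=\max_{S_\infty}\rho_t .
\]
For small $t$ the maximum is attained only outside $K^*$, at points where $|f\circ\Phi_t|$ is bounded below. Hence $m$ is Lipschitz near $0$.

Let $p_0$ be a maximum point for $t=0$. Then $V(p_0)\ne0$, so $t\mapsto\rho_t(p_0)$ is strictly subharmonic near $0$ and has no local maximum there. Thus $m$ is not constant near $0$. By Rademacher's theorem there is a small $t$ at which $m$ is differentiable and $dm\ne0$. Let $p$ be a maximum point for this $t$. The function $t'\mapsto\rho_{t'}(p)$ touches $m$ from below at $t$, and therefore $V\rho_t(p)\ne0$.

Put $q=\Phi_t(p)$, and let $\varphi$ be the composite of $\Phi_t$ with $f(x)\exp(2\delta\sum x_i\bar q_i)$, scaled so that $\varphi(p)=1$. Then
\[
\log|\varphi|=\rho_t-\delta|\Phi_t-q|^2+\text{const}.
\]
So $|\varphi|<1$ on $S_\infty\setminus\{p\}$, and $V\varphi(p)\ne0$. Near $p$ we can use $\log\varphi$ and first integrals of $V$ as coordinates. Hence, for small $\epsilon>0$, the function $e^\epsilon\varphi$ has a flow box containing $S_\infty\cap\{|e^\epsilon\varphi|\ge1\}$, and $|e^\epsilon\varphi|<1$ on $K^*$. By compactness the box also contains $S\cap\{|e^\epsilon\varphi|\ge1\}$ for some $S\in\mathcal S$. Then $S\cap\{|e^\epsilon\varphi|\le1\}$ belongs to $\mathcal S$ and does not contain $p$, a contradiction.
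\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We treat one unknown function first, and then replace the components of a formal solution one at a time, as in the removal of singularities of Gromov and Eliashberg \cite[\S2.1]{pdr}. The analytic core is the following lemma, proved in \S\ref{sub:cross}. The notation is that of \S\ref{sub:adm}.

\begin{lem}\label{lem:cross}
Let $S^-$ be obtained from a convex compact set $S$ by a cut. Then every admissible pair on $S^-$ is a uniform limit on $S^-$ of pairs that are admissible on $S$.
\end{lem}

\subsection{One unknown function}
\begin{prop}\label{prop:one}
Let $(g,h)$ be admissible on a convex compact set $K$. Then $g$ is a uniform limit on $K$ of functions $u\in\cO(X)$ such that $Du$ has no zeros and $ju$ is homotopic to $F$ through formal solutions.
\end{prop}

There are three steps:
\begin{enumerate}[(1)]
\item We solve the problem on the zero set $Y$ of $V$.
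\item We extend the solution to $X$ by crossing cuts.
\item We construct the homotopy.
\end{enumerate}

\textit{Step 1.}
Let $Q\supset K$ be a convex compact set, and put $K^*=K\cup(Y\cap Q)$. This set is convex. Indeed, a point of $Q\setminus K^*$ is separated from it by $f_1f_2^s$ with $s$ large, where $f_1$ vanishes on $Y$ but not at the point and $f_2$ separates the point from $K$. We approximate $(g,h)$ by pairs admissible on $K^*$.

Let $U$ be a small Runge Stein neighborhood of $K$ on which the pair is admissible. On $Y\cap U$ we have $c(g-F^0)=\Omega h\,\ee(h)$. Define a function $w$ on $Y\cap U$ by
\[
w=\frac hc\ \text{ where }c\ne0,\qquad w=\frac{g-F^0}{\Omega\,\ee(h)}\ \text{ where }\ee(h)\ne0 .
\]
The two formulas agree where both apply. They cover $Y\cap U$ because $h=0$ on $Y'$. Thus $w$ is holomorphic, and on $Y\cap U$ it satisfies $cw=h$ and $g=F^0+\Omega w\,\ee(cw)$.

By Theorem~\ref{thm:cartan}, we can approximate $w$ on compact subsets of $Y\cap U$ by $\tilde w\in\cO(X)$. By parts (b) and (c) of that theorem, there is then $u\in\cO(X)$, close to $g$ on a neighborhood of $K$, with
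\[
u=F^0+\Omega\tilde w\,\ee(c\tilde w)\quad\text{on }Y .
\]
On $Y$ we get $Du=cu+b=\Omega e^{c\tilde w}$. On $K$ we get $Du=\Omega e^H$ with $H$ close to $h$, by Remark~\ref{rem:open}. Both logarithms vanish on $Y'$. Both are close to $h$ on $K\cap Y$, so they agree there. This gives an admissible pair on $K^*$.

\textit{Step 2.}
The pair just constructed is admissible on a neighborhood of $K^*$. By Lemma~\ref{lem:peel}, this neighborhood contains a set $S_s\supset K^*$ obtained from $Q$ by finitely many cuts. Applying Lemma~\ref{lem:cross} $s$ times, we approximate $(g,h)$ on $K$ by pairs admissible on $Q$. Repeat this along an exhaustion of $X$ by convex compact sets, with summable errors. In the limit we obtain $u,H\in\cO(X)$ such that $u$ is as close to $g$ on $K$ as we wish, and
\[
Du=\Omega e^H,\qquad H|_{Y'}=0 .
\]

\textit{Step 3.}
There is a continuous section $\Theta$ of $J$ with $L\Theta=\Omega H$. Where $\ee(H)\ne0$ we can take $(ju-F)/\ee(H)$, and on $X\setminus Y'$ the map $L$ is surjective. These two open sets cover $X$, so a partition of unity gives $\Theta$. The sections
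\[
F_t=F+t\,\ee(tH)\,\Theta,\qquad 0\le t\le1,
\]
satisfy $D(F_t)=\Omega e^{tH}$. Finally, $D$ equals $\Omega e^H$ along the straight segment from $F_1$ to $ju$. This proves Proposition~\ref{prop:one}.\qed

\subsection{Several unknown functions}
We now prove Theorem~\ref{thm:main}. Steps 1--3 give (a), and Step 4 gives (b).

\textit{Step 1.}
We reduce to $l=1$. Add unknown functions $\lambda_1,\dots,\lambda_l$ and put $D=\sum\lambda_iD_i$, which is multi-affine. On a Stein neighborhood of $K$, Cartan's Theorem~B gives holomorphic $\lambda_i$ with $\sum\lambda_iD_i(jf)=1$. On $X$ the same equation, with $F$ in place of $jf$, has a continuous solution. The equation is affine in $\lambda$, so a partition of unity yields a formal solution of $D\ne0$ that extends $F$ and is the jet of a holomorphic map near $K$. Forgetting $\lambda$ takes solutions and formal solutions of $D\ne0$ to those of $\cR$. So we may assume that $\cR=\{D\ne0\}$.

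\textit{Step 2.}
We make $F$ holomorphic. For $G\in\cR_x$, let $L_i$ be the linear part of $D$ in the $i$th summand at $G$. For $t\in J_x$, let $s_i(G,t)$ be obtained from $G$ by adding $D(G)\,\ee(L_it)\,t$ to the $i$th component. Then
\[
D(s_i(G,t))=D(G)e^{L_it}\ne0 ,
\]
and the derivative of $s_i$ at $t=0$ is multiplication by $D(G)$. The composite of $s_1,\dots,s_m$ is therefore a dominating spray for $\cR\to X$.

Choose convex compact sets $K_1\supset\dots\supset K_{m+1}=K$, each a neighborhood of the next, such that $F=jf$ near $K_1$. By Theorem~\ref{thm:oka}, $F$ is homotopic to a holomorphic section of $\cR$ that is as close to $jf$ on $K_1$ as we wish.

\textit{Step 3.}
Suppose that we have reached a holomorphic section
\[
(ju_1,\dots,ju_{i-1},F_i,\dots,F_m)
\]
of $\cR$ that is close to $jf$ on $K_i$. Freezing all components except the $i$th puts us in the setting of \S\ref{sub:adm}, with $F_i$ as the fixed holomorphic section. The quotient $Df_i/\Omega$ is close to $1$ on $K_i$ and equals $1$ on $Y'$. So $f_i$ and the principal logarithm of this quotient form an admissible pair on $K_i$.

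By Proposition~\ref{prop:one}, we can replace $F_i$ by a jet $ju_i$, through a homotopy of formal solutions, with $u_i$ close to $f_i$ on $K_i$. The new section is holomorphic and is close to $jf$ on $K_{i+1}$. After $m$ steps we obtain (a).

\textit{Step 4.}
Let $u^0$ and $u^1$ be solutions, joined by a homotopy $F_\tau$, $0\le\tau\le1$, of formal solutions. We look for a holomorphic map $v\colon X\times\C\to\C^m$ such that
\[
(1-t)u^0+tu^1+t(1-t)v(\cdot,t)
\]
is a solution for every $t\in\C$. This is a multi-affine relation for $v$ over the Stein manifold $X\times\C$. By (a) it suffices to find a formal solution.

Put $G^1=(1-t)ju^0+t\,ju^1$ and $G^0=F_{\tau(t)}$, where $\tau(t)$ is the point of $[0,1]$ nearest to $\Re t$. These agree on $X\times\{0,1\}$. Since $\cR$ is open, a cutoff function gives a continuous family $G$ of sections of $\cR$ that equals $G^1$ near $X\times\{0,1\}$ and $G^0$ outside a slightly larger neighborhood. Then $(G-G^1)/(t(1-t))$, extended by zero and given zero $t$-derivative, is the required formal solution. This proves (b).\qed

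\subsection{Crossing a cut}\label{sub:cross}
It remains to prove Lemma~\ref{lem:cross}. Let $\varphi$, $P$ and $N$ be as in Definition~\ref{def:cut}. Put $\psi=\log|\varphi|$, so that $\psi=\Re\zeta$ on $P$. By Remark~\ref{rem:open}, we may assume that $g\in\cO(X)$, that $(g,h)$ is admissible on a convex compact neighborhood $K_1$ of $S^-$, and that $h$ is holomorphic near $K_1$.

Integrating in $\zeta$, we find $u_0,\mu\in\cO(P)$ with $Du_0=0$, $V\mu+c\mu=0$ and $\mu$ nowhere zero. Then
\begin{equation}\label{eq:normal}
D(u_0+\mu G)=\mu N\,\pa_\zeta G
\end{equation}
for every function $G$. Choose a holomorphic logarithm $\ell$ of $\Omega/(\mu N)$ on $P$, and put
\[
\Gamma=(g-u_0)/\mu\ \text{ on }P,\qquad k=h+\ell\ \text{ on }P\cap K_1 .
\]
Thus $\pa_\zeta\Gamma=e^k$ on $P\cap K_1$.

Choose smaller flow boxes $P'\Subset P''\Subset P$ with the cap inside $P'$. For small $\delta>0$ we have $S\cap\{\psi\ge-2\delta\}\subset P'$ and $S\cap\{\psi\le3\delta\}\subset\operatorname{int}K_1$. The set $S\cap\{\psi\ge-\delta\}$ has a basis of Stein neighborhoods, obtained by intersecting those of $S$ with $P'$ and with half-spaces $\{\Re\zeta>-\delta'\}$, $\delta'>\delta$. So, if $\delta$ is small enough, this set lies in a strongly pseudoconvex domain
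\[
W_1\Subset P'\cap\{\Re\zeta>-2\delta\}
\]
with the following property:
\begin{equation}\label{eq:disk}
(\zeta,z)\in W_1,\quad \Re\zeta\le3\delta,\quad |t-\zeta|\le5\delta\quad\Longrightarrow\quad(t,z)\in K_1\cap P''.
\end{equation}
We also fix an open set $W_2$ with $S\cap\{\psi\ge-\delta\}\subset W_2\Subset W_1$.

From now on $\Lambda$ is a large parameter, and $C$ denotes constants independent of $\Lambda$. The proof has three steps:
\begin{enumerate}[(1)]
\item We construct solutions on thin strips and estimate their differences.
\item We glue them to a solution on $W_2$.
\item We glue this solution to $g$.
\end{enumerate}

\textit{Step 1.}
Lemma~\ref{lem:bw}, applied to $h$, gives functions $k_\Lambda=h_\Lambda+\ell\in\cO(P)$ and a constant $C_0\ge1$ such that
\begin{equation}\label{eq:k}
|k_\Lambda-k|\le e^{-\Lambda}\ \text{ on }P\cap K_1,\qquad |k_\Lambda|+|\pa_\zeta k_\Lambda|\le e^{C_0\Lambda}\ \text{ on }P''.
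\end{equation}
Put
\[
M=2C_0\Lambda/\delta,\qquad \xi(\zeta)=e^{M(\zeta-\delta)},\qquad \omega=\exp(k_\Lambda+\xi).
\]
Then
\begin{equation}\label{eq:xi}
|\xi|\le e^{-\Lambda}\ \text{ if }\Re\zeta\le\delta/2,\qquad |\xi|\ge e^{2C_0\Lambda}\ \text{ if }\Re\zeta\ge2\delta .
\end{equation}
We cover $W_1$ by the strips
\[
I_j=\Bigl\{|\Im\zeta-y_j|<\frac{5\pi}{4M}\Bigr\},\qquad y_j=\frac{(2j+1)\pi}{M},
\]
using only those that meet $W_1$. Only consecutive strips intersect, and $|\arg\xi|<\pi/4$ on $I_{j-1}\cap I_j$. Define functions on $P$ by
\[
G_j(\zeta,z)=\Gamma(iy_j,z)+\int_{iy_j}^{\zeta}\omega(t,z)\,dt .
\]
They all have the nonvanishing derivative $\pa_\zeta G_j=\omega$. Consecutive ones differ by the periods
\[
d_j(z)=G_j-G_{j-1}=\int_{iy_{j-1}}^{iy_j}(\pa_\zeta\Gamma-\omega)(t,z)\,dt .
\]

Let $(\zeta,z)\in W_1\cap I_{j-1}\cap I_j$, let $|\zeta'-\zeta|<\pi/(12M)$, and put $\xi'=\xi(\zeta')$. Then $|\arg\xi'|<\pi/3$, so $\Re\xi'\ge|\xi'|/2$. We claim that
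\begin{equation}\label{eq:period}
(1+|\xi'|)\,|d_j(z)|\le Ce^{-\Lambda}\,|\omega(\zeta',z)| .
\end{equation}

Suppose first that $\Re\zeta\le3\delta$. By \eqref{eq:disk}, the segment of integration and the point $(\zeta',z)$ lie in $K_1\cap P''$. On the segment $\pa_\zeta\Gamma=e^k$, so \eqref{eq:k} and \eqref{eq:xi} give $|d_j(z)|\le Ce^{-\Lambda}$. Also $|k_\Lambda(\zeta',z)|\le C$, so $|\omega(\zeta',z)|\ge e^{|\xi'|/2}/C$. This gives \eqref{eq:period}.

Suppose next that $\Re\zeta>3\delta$. Then $e^{C_0\Lambda}\le|\xi'|^{1/2}$ by \eqref{eq:xi}, and \eqref{eq:k} gives
\[
|d_j(z)|\le C\exp\bigl(|\xi'|^{1/2}\bigr),\qquad |\omega(\zeta',z)|\ge\exp\bigl(|\xi'|/2-|\xi'|^{1/2}\bigr).
\]
Since $|\xi'|\ge e^{2\Lambda}$, we again get \eqref{eq:period}.

\textit{Step 2.}
We turn the periods into small changes of the variable $\zeta$. Keep the point $(\zeta',z)$ as above. On the disk $|t-\zeta'|\le1/M$ we have
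\[
|\pa_\zeta(k_\Lambda+\xi)(t,z)|\le CM(1+|\xi'|).
\]
This follows in the first case from \eqref{eq:disk} and Cauchy's estimate, and in the second from \eqref{eq:k}. Hence, for a large constant $C_1$, the function $k_\Lambda+\xi$ stays within $1/10$ of its central value on the disk about $\zeta'$ of radius
\[
R=\frac{1}{C_1M(1+|\xi'|)} .
\]
On this disk each $G_j(\cdot,z)$ is injective, and its image contains the disk of radius $R|\omega(\zeta',z)|/2$ about $G_j(\zeta',z)$. By \eqref{eq:period},
\[
|d_j(z)|\le CMe^{-\Lambda}R\,|\omega(\zeta',z)|,
\]
and $Me^{-\Lambda}\to0$. Let $e$ and $o$ be the even and the odd index among $j-1$ and $j$. It follows that there is a unique $\gamma$ with $|\gamma|<R$ and
\begin{equation}\label{eq:gamma}
G_e(\zeta'+\gamma,z)=G_o(\zeta',z).
\end{equation}
It depends holomorphically on $(\zeta',z)$, and $|\gamma|\le2|d_j(z)/\omega(\zeta',z)|\le Ce^{-\Lambda}$.

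Apply Lemma~\ref{lem:glue}\,(b) on $W_1$, taking for $A$ the union of the even strips, for $B$ the union of the odd strips, $\theta=\zeta'-\zeta$ and $r=\pi/(12M)$. We can choose $\chi$ to be a function of $\Im\zeta$ with $\kappa\le CM$. The hypothesis $\kappa\eta\le r/4$ holds for large $\Lambda$, because $M^2e^{-\Lambda}\to0$. We obtain $\beta_j\in\cO(W_1\cap I_j)$ with $|\beta_j|\le CMe^{-\Lambda}$ such that, by \eqref{eq:gamma}, the functions
\[
G(\zeta,z)=G_j(\zeta+\beta_j(\zeta,z),z)
\]
agree on the overlaps. They define $G\in\cO(W_1)$.

The narrower strips $|\Im\zeta-y_j|<9\pi/(8M)$ still cover $W_2$. On their intersections with $W_2$, Cauchy's estimate gives $|\pa_\zeta\beta_j|\le CM^2e^{-\Lambda}$. Hence $\pa_\zeta G=e^{k^*}$ there, with
\[
k^*=(k_\Lambda+\xi)(\zeta+\beta_j,z)+\log(1+\pa_\zeta\beta_j).
\]
On an overlap, the two values of $k^*$ are logarithms of the same number, and they differ by less than $1$ because $|\gamma|<R$. So they coincide, and $k^*\in\cO(W_2)$.

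Finally, let $(\zeta,z)\in W_2\cap I_j$ with $\Re\zeta\le\delta/3$. By \eqref{eq:disk}--\eqref{eq:xi}, we have $\omega-\pa_\zeta\Gamma=O(e^{-\Lambda})$ on the segment from $iy_j$ to $\zeta+\beta_j$. Therefore
\begin{equation}\label{eq:conv}
G\to\Gamma\ \text{ and }\ k^*\to k\quad\text{uniformly on }W_2\cap\{\Re\zeta\le\delta/3\}\text{ as }\Lambda\to\infty .
\end{equation}

\textit{Step 3.}
Choose a strongly pseudoconvex neighborhood $W$ of $S$, independent of $\Lambda$, so thin that $\varphi$ is holomorphic near $\overline W$ and
\[
\overline W\cap\{\psi\ge-\delta/2\}\subset W_2,\qquad \overline W\cap\{\psi\le\delta/2\}\subset K_1 .
\]
Put $A=W\cap\{\psi<\delta/4\}$ and $B=W\cap\{\psi>-\delta/4\}$. Take $\chi$ to be a fixed function of $\psi$, so that now $\kappa$ does not depend on $\Lambda$. By Lemma~\ref{lem:glue}\,(a), there are bounded functions $p_A\in\cO(A)$ and $p_B\in\cO(B)$ with $k+\log\mu=p_A-p_B$ on $A\cap B$. For $x=(\zeta,z)\in A\cap B$ and $|\theta|<r$, with $r$ small, put
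\[
\gamma(x,\theta)=e^{-p_A(x)}\mu(x)\bigl(G(\zeta+e^{p_B(x)}\theta,z)-\Gamma(\zeta,z)\bigr)-\theta .
\]
With $\Gamma$ in place of $G$ this expression is $O(|\theta|^2)$, since $\pa_\zeta\Gamma=e^k$. So \eqref{eq:conv} gives $\sup|\gamma|\le Cr^2$, with $C$ independent of $r$, once $\Lambda$ is large in terms of $r$.

For small $r$, Lemma~\ref{lem:glue}\,(b) yields $\theta_A$ and $\theta_B$ bounded by $Cr^2$. Put $\beta=e^{p_B}\theta_B$. The points $(\zeta+\beta,z)$ with $(\zeta,z)\in B$ lie in $W_2$. By the definition of $\gamma$, the formulas
\[
u=g+e^{p_A}\theta_A\ \text{ on }A,\qquad u=u_0+\mu\,G(\zeta+\beta,z)\ \text{ on }B
\]
agree on $A\cap B$ and define $u\in\cO(W)$.

The function $u$ is close to $g$ on the fixed neighborhood $A$ of $S^-$. So $(u,H)$ is admissible on $S^-$ for some $H$ close to $h$. On the cap, which is a compact subset of $B$, the derivative $\pa_\zeta\beta$ is small by Cauchy's estimate. There \eqref{eq:normal} gives $Du=\Omega e^{H'}$ with
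\[
H'=k^*(\zeta+\beta,z)+\log(1+\pa_\zeta\beta)-\ell .
\]
On $S\cap\{\psi=0\}$, \eqref{eq:conv} shows that $H'$ is close to $k-\ell=h$, and hence $H'=H$ there. The cap does not meet $Y'$, because $V$ has no zeros in $P$. Thus $H$ and $H'$ together with $u$ form an admissible pair on $S$. Choosing $r$ small and then $\Lambda$ large makes this pair as close to $(g,h)$ on $S^-$ as we wish. This proves Lemma~\ref{lem:cross}, and with it Theorem~\ref{thm:main}.\qed

\begin{rem}
An orbit of $V$ can meet $S^-\cap P$ in several pieces which the cap joins together. The naive extension, obtained by integrating $e^{k_\Lambda}$, then fails because of the periods $d_j$, which can be very large. The factor $e^{\xi}$ does not make them small. It makes $\pa_\zeta G$ so large on the overlaps that a tiny change of $\zeta$ absorbs them.

The use of a rapid oscillation is borrowed from convex integration \cite[\S2.4]{pdr}. The division of the cap into thin strips was suggested by the work of Alarc\'on and Forstneri\v c \cite{a-f}. The function $\ee$ is a standard device for avoiding the graph of a meromorphic function; compare Buzzard and Lu \cite{b-l}.
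\end{rem}

\begin{rem}
The gluing in \S\ref{sub:cross} uses the fact that the inequality $\pa_\zeta G\ne0$ is preserved by reparametrizing the orbits. This is special to order one, and we do not know whether Theorem~\ref{thm:main} holds for relations of higher order. We have also compared the spaces of solutions and of formal solutions only at the level of path components.
\end{rem}

\end{document}
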